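# The unitary dual of $p$-adic symplectic, orthogonal and metaplectic groups: a character criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for an arbitrary irreducible representation of a $p$-adic symplectic or split odd orthogonal group to be unitary. Its character is expanded, over its good parity part, as a Laurent polynomial in Speh representations. Unitarity means that the good parity part is of Arthur type, that all poles are simple, and that two parity rules hold. The explicit theta correspondence of Bakić and Hanzer then decides unitarity for all orthogonal and metaplectic groups.

## 1. Results

Let $K$ be a non-archimedean local field of characteristic zero. Let $G_n$ be $\mathrm{Sp}_{2n}(K)$ or split $\mathrm{SO}_{2n+1}(K)$. The unitary dual of $G_n$ was known in the following cases:

- generic representations [LMT] and unramified representations [Ba, MT];
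- corank at most three [T4] and corank four [LLW];
- good parity, where unitary means of Arthur type (Atobe–Mínguez [AM]);
- Speh representations twisted by less than $\frac12$ and induced over a representation of Arthur type [AM, HJLLZ];
- purely bad parity over the trivial group (Lo [Lo]).

We treat all irreducible representations.

Write $M(s)=M|\det|^s$. Call $\pi$ *real* if its cuspidal support consists of a cuspidal representation $\sigma$ of some $G_m$ and of representations $\rho(x)$, with $\rho$ self-dual and $x\in\mathbb R$. Every irreducible unitary representation is irreducibly induced from a unitary representation of a general linear group and a real unitary one [T3]. So we consider only real $\pi$.

A *vertex* is a triple $v=(\rho,a,b)$, with $\rho$ self-dual cuspidal and $a,b\ge1$. We often omit $\rho$. The Speh representation $u_v$ is the socle of
$$\mathrm{St}(\rho,a)(\tfrac{1-b}2)\times\dots\times \mathrm{St}(\rho,a)(\tfrac{b-1}2).$$
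Put $u_v=1$ if $ab=0$. The vertex is *good* if $\rho\otimes S_a\otimes S_b$ has the type of the dual group, and *bad* otherwise. Its *neighbours* $(a,b\pm1)$, $(a\pm1,b)$ have the opposite parity. A cuspidal representation is good if it lies in the support of a good $u_v$.

Let $\mathcal R$ be the polynomial ring over $\mathbb Z$ on the real segments (essentially square-integrable representations) $\delta$ whose support is not good, with $\delta$ and $\delta^\vee$ identified. Let $Y$ be the good parity part of $\pi$, obtained by keeping only the good summands of its $L$-parameter. In the Grothendieck group,
$$\pi=F_\pi\rtimes Y\quad\text{for a unique }F_\pi\in\mathcal R .$$

A *site* is a pair $p=(v,t)$, where $0<t\le\frac12$ if $v$ is good and $0\le t<\frac12$ if $v$ is bad. It is *free* if $t<\frac12$ and a *root* if $t=\frac12$. Its neighbours are the sites $(w,\frac12-t)$ with $w$ a neighbour of $v$. Put
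$$X_p=u_v(t),\qquad A_p=(u_{a,b+1}\times u_{a,b-1})(\tfrac12-t),\qquad B_p=(u_{a+1,b}\times u_{a-1,b})(\tfrac12-t).$$
In $\mathcal R$ we have
$$X_p\cdot u_v(1-t)=A_p+B_p .$$
For a root this reads $X_p^2=A_p+B_p$. A *monomial* is a finite product $\prod X_p^{n_p}$, with $n_p\in\mathbb Z$ at free sites and $n_p\in\{0,1\}$ at roots. Every element of $\mathcal R$ is uniquely a linear combination of monomials (Proposition 3.2).

**Theorem A.** *A real irreducible representation $\pi=F_\pi\rtimes Y$ of $G_n$ is unitary if and only if $Y$ is of Arthur type and every monomial $\prod X_p^{n_p}$ of $F_\pi$ satisfies the following conditions.*

1. *$n_p\ge-1$ for all $p$.*
2. *If $u_v\rtimes Y$ is reducible, then $\sum_t n_{(v,t)}$ is even.*
3. *If $n_{(v,t)}=-1$, then $\sum_{t'>t}n_{(v,t')}$ is odd when $u_v(\frac12)\rtimes Y$ is reducible, and even otherwise.*

This is a finite test that involves no Hermitian forms. It is not a closed list of Langlands parameters: its input $F_\pi$ is ordinary Kazhdan–Lusztig data [So]. The conditions on $Y$ are decided by the algorithms of [At1, At2].

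**Corollary B.** *Let $\xi$ be an irreducible representation of any orthogonal group over $K$, or a genuine irreducible representation of a metaplectic group. Let $\theta_N(\xi)$ be its theta lift to $\mathrm{Sp}_{2N}$, $\mathrm{Mp}_{2N}$ or split $\mathrm O_{2N+1}$, according as the group is even orthogonal, odd orthogonal or metaplectic. For large $N$, $\xi$ is unitary if and only if $\theta_N(\xi)$ is.*

The Langlands data of $\theta_N(\xi)$ are given by [BH, Theorem 6.1]. So Theorem A decides the unitarity of $\xi$ after at most two explicit lifts.

**Examples.** For $\frac12<s<1$, the representation $u_v(s)\rtimes Y$ is unitary exactly when $u_v\rtimes Y$, $u_v(\frac12)\rtimes Y$ and $u_w\rtimes Y$, for all neighbours $w$ of $v$, are irreducible. For products of such factors with $v$ good, conditions (2) and (3) become the parity and interlacing rules familiar from [LMT, Ba].

The idea of inducing with unitary Speh representations to simplify a representation is due to Tadić [T1], and is used in [AM, Lo]. We use the Laurent phenomenon for cluster algebras to follow all the constituents at once. The main new step, Theorem 5.1, shows that these constituents form a connected graph. Positivity can then be tested on one edge at a time.

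## 2. Results used

**(T1) Speh representations** [T1, T2, LM1].

- (a) The product $u_{\rho,a,b}(s)\times u_{\rho',a',b'}(s')$ is irreducible if the supports lie on different lines $\rho(x+\mathbb Z)$, or if $|s-s'|<1+\frac12(|a-a'|+|b-b'|)$. In particular, $u_v(s)\times\chi$ is irreducible for every cuspidal $\chi$ in the support of $u_v(s)$. A product of twisted Speh representations is irreducible if all pairwise products are.
- (b) The constituents of $u_{a,b}(\frac12)\times u_{a,b}(-\frac12)$ are $u_{a,b+1}\times u_{a,b-1}$ and $u_{a+1,b}\times u_{a-1,b}$.
- (c) If $u_v(s)$ has Langlands segments $\delta[x_i,y_i]$, its character is $\det(\delta[x_i,y_j])$.
- (d) The product $u_v(s)\times u_v(-s)$ is unitary for $0\le s<\frac12$ and not unitary for $\frac12<s<1$.

**(T2) Intertwining operators** ([KKKO, §§3.2, 4.1]; see [LM2] for the $p$-adic setting). Let $X,M$ be irreducible representations of general linear groups. Consider the standard operator $M\times X(z)\to X(z)\times M$ and the one in the opposite direction. Their product is a scalar $\mu(z)$ depending only on cuspidal supports. Let $o_X(M)$ be the order of the first operator at $z=0$. Let $d(X,M)\ge0$ be the order of $\mu$ minus the orders of the two operators.

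The number $d$ is subadditive, in each argument, on subquotients of products. For two cuspidal representations it is $1$ if they are linked and $0$ otherwise. Now let $X$ be a twisted Speh representation.

- (a) We have $d(X,M)=0$ if and only if $X\times M$ is irreducible. The leading terms of both operators are then invertible, and we say that $M$ *commutes* with $X$. If all $M_i$ commute with $X$, then $o_X$ equals $\sum o_X(M_i)$ on every constituent of $\prod M_i$.
- (b) If $d(X,M)=1$, then $X\times M$ has two constituents. They lie in adjacent Jantzen layers, both commute with $X$, and their values of $o_X$ differ by one.

The extreme exponents of $X$ occur once. Hence $d(X,M)\le1$ if only one member of the cuspidal support of $M$ lies outside the support of $X$. In particular $d(X,X(\pm1))=1$.

**(T3) Jantzen decomposition** [J]. Partition the $\rho(x)$ into the sets $\rho(\pm x+\mathbb Z)$. Real irreducible representations over $\sigma$ correspond bijectively to tuples of irreducible representations over $\sigma$, one supported on each set. This is compatible with Langlands data and, in Grothendieck groups, with induction. If $2x\notin\mathbb Z$, then $M\rtimes\sigma$ is irreducible for every irreducible $M$ supported on $\rho(x+\mathbb Z)$.

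**(T4) Irreducibility.** For every site, $X_p\rtimes\sigma$ is irreducible [At1, LT]. Let $Y$ be of Arthur type and let the $u_i$ be twisted Speh representations. Then $\prod u_i\rtimes Y$ is irreducible if all $u_i\rtimes Y$, and all $u_i\times u_j$ and $u_i\times u_j^\vee$ with $i\ne j$, are irreducible [BS, Theorem 1.2].

**(T5) Arthur type.** Representations of Arthur type are unitary. If $\pi$ is unitary, then $Y$ is of Arthur type [AM, Theorem 3.1]. Let $Y$ be of Arthur type and let $0<t_j<\frac12$. Then $\prod u_{v_j}(t_j)\rtimes Y$ is unitary if and only if each $v$ with $u_v\rtimes Y$ reducible occurs an even number of times among the $v_j$ ([AM, Theorem 4.1], [HJLLZ, Theorem 1.3]).

The results in (T4) and (T5) rest on Arthur's endoscopic classification.

**(T6) Nonvanishing** ([LM2, §2.1], after Kang–Kashiwara–Kim–Oh). Let $W,X,\tau$ be irreducible, let $0\neq S\subset X\rtimes\tau$, and let $W\times X\to Z$ be nonzero. Then the composite $W\rtimes S\to W\times X\rtimes\tau\to Z\rtimes\tau$ is nonzero.

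We also use the following standard facts. The Mœglin–Vignéras–Waldspurger duality is exact and contravariant, fixes irreducible representations, and exchanges $M\rtimes\tau$ with $M^\vee\rtimes\tau$. Real irreducible representations are Hermitian. An induced Hermitian form is definite exactly when the inducing form is. Unitarity is constant in continuous irreducible Hermitian families and passes to all constituents of a limit. On crossing a reducibility point, the signature changes exactly on the odd Jantzen layers.

## 3. Laurent expansions

Fix $\sigma$. The map $F\mapsto F\rtimes\sigma$ sends products of segments to standard modules. It identifies $\mathcal R$ with the span of the real irreducible representations whose good part is $\sigma$. Call $F$ *simple* if $F\rtimes\sigma$ is irreducible, and *effective* if it is a sum of simple elements. By (T3), the constituents of $F\rtimes Y$ correspond to those of $F\rtimes\sigma$.

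For $\delta$ a unitary segment of $\mathrm{GL}_k$, give $\delta(s)$ the degree $ks^2$. Let $\operatorname{lt}F$ be the part of $F$ of top degree. By the Langlands classification, $\operatorname{lt}F$ is the standard module of $F$ when $F$ is simple. Thus a product of simple elements $F_1F_2$ contains the simple element with leading term $\operatorname{lt}F_1\operatorname{lt}F_2$.

Call a monomial *positive* if all $n_p\ge0$.

**Lemma 3.1.** *The positive monomials are distinct simple elements. The $X_p$ with $p$ free are pairwise non-associate primes of $\mathcal R$.*

*Proof.* Simplicity follows from (T1a) and (T4). For fixed $(\rho,a)$, the largest absolute centre of a segment in $\operatorname{lt}X_p$ is $\frac{b-1}2+t$. Two sites share this value only if they have the form $(a,b,0)$ and $(a,b-1,\frac12)$. The first then contains that segment twice and the second once. So a positive monomial can be recovered from its leading term, starting from the largest centres.

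By (T1c), $X_{(a,b,t)}$ is linear in its longest segment, with coefficient $\pm X_{(a-1,b-1,t)}$. By induction this coefficient is a unit or a prime. If it is a prime, it does not divide $X_{(a,b,t)}$, because their leading terms involve segments of different lengths. Hence $X_{(a,b,t)}$ is prime. ∎

A *class* is a set $\rho(\pm x+\mathbb Z)$ that is not good. Its *heights* are the absolute values of its exponents. When a class is fixed, $h(F)$ denotes the largest height of that class in the support of $F$, or $-\infty$ if there is none. A site has height $h(p)=\frac{a+b}2-1+t$. If $p$ is free, the next height in its class is $h(p)+1-2t$.

### The cluster structure

Fix a line $\rho(x+\mathbb Z)$ in a class, and a height $H$. Let $R_H$ be the polynomial ring on the segments of this line with exponents in $[-H,H]$. Here we do not identify $\delta$ with $\delta^\vee$. For each $v$, let $x_v=u_v(s)$ be the unique twist on this line with $-\frac12<s\le\frac12$. Put $x_v'=u_v(s-1)$ if $s>0$, and $x'_v=u_v(s+1)$ otherwise. Then
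$$x_{a,b}\,x'_{a,b}=x_{a,b+1}x_{a,b-1}+x_{a+1,b}x_{a-1,b}.$$

By (T1c), $R_H$ is the coordinate ring of a unitriangular group, and the twisted Speh representations in it are the solid minors. They are cluster variables for its standard cluster structure, and the octahedron relations (T1b) are mutations [BFZ, Sp]. The $x_v\in R_H$ form a cluster with the displayed exchange relations. The frozen variables are those whose support fills the whole range.

The Laurent phenomenon [FZ] gives, for any set $I$ of pairwise non-adjacent mutable vertices,
$$R_H\subset\mathbb Z\big[x_v,x_v'\ (v\in I),\ \ x_w^{\pm1}\ (w\notin I\text{ mutable}),\ \ x_w\ (w\text{ frozen})\big].\tag{$*$}$$
Indeed, expand an element as $\sum c_k\prod_{v\in I}x_v^{k_v}$. Mutating at the $v$ with $k_v<0$ shows that $c_k$ is divisible by the corresponding powers of the exchange binomials.

The monomials with non-negative exponents in this cluster, or in an adjacent one, are irreducible by (T1a). So effective elements have non-negative coefficients in them after denominators are cleared.

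In $\mathcal R$, the $x_v$ become the $X_p$ of the class. The frozen variables become the free sites of height $H$. At a root, both $x_v$ and $x_v'$ become $X_p$.

### Poles and edges

Let $p=(v,t)$ be free. Write $\operatorname{ord}_pF$ for the least exponent of $X_p$ in the monomials of $F$. Let $\Lambda_p$ be the ring spanned by the monomials with $n_p\ge0$. A bar denotes reduction modulo $X_p\Lambda_p$.

The quotient ring is free over the Laurent polynomials in the other free variables. Hence the root variables are not zero divisors in it. Multiplication by a neighbour of $p$ permutes its monomials: for $t=0$, one of the two terms in the square of a neighbour contains $X_p$. Put
$$\theta_p=\bar B_p/\bar A_p .$$
We let $\theta_p$ act on all monomials, keeping $n_p$ fixed. If $t=0$, then $\bar A_p^2$ and $\bar B_p^2$ both equal the product of the four $X_{(a\pm1,b\pm1,0)}$. So $\theta_p^2=1$ in that case.

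**Proposition 3.2.** *Let $F\in\mathcal R$.*

- (a) *$F$ is uniquely an integral combination of monomials. The coefficients are non-negative if $F$ is effective.*
- (b) *If $h(F)\le H$ in some class, then only sites of height at most $H$ in that class occur, and $F$ has no pole at height $H$.*
- (c) *Let $0<t<\frac12$ and let $F$ be effective. After multiplication by a positive monomial in the other free variables, $F$ is a sum of simple elements $X_p^km$ and $u_v(1-t)^km$. Here $k\ge0$, and $m$ is a positive monomial not involving $p$.*
- (d) *If $t=0$ and $\operatorname{ord}_pF=-k<0$, then $\overline{X_p^kF}$ is $\theta_p$-invariant.*

*Proof.* Apply $(*)$ in each class. Taking $I$ to be the set of roots and using Lemma 3.1 gives (a) and (b). Taking $I=\{v\}$ in the class of $p$ gives (c), because the listed elements are simple by (T1a) and (T3).

For (d), localize $\Lambda_p$ at the root variables and at $A_p-B_p$. This ring contains
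$$u_v(1)=\frac{A_p^2-B_p^2}{X_p(A_p-B_p)},$$
so it contains $\mathcal R$ by $(*)$. Therefore a power of $1-\theta_p$ kills $\overline{X_p^kF}$. Since $(1-\theta_p)^2=2(1-\theta_p)$, the first power does. ∎

Call an effective $F$ *tame* if it satisfies condition (1) of Theorem A. Put $\operatorname{res}_pF=\overline{X_pF}$. By (c) and (d), the monomials of a tame $F$ with $n_p=-1$, counted with multiplicity, split uniquely into pairs $\{m,\theta_pm\}$. We call these pairs the *$p$-edges* of $F$.

Say that $F$ is *connected* if all its nonzero coefficients are $1$ and its edges connect its monomials. The edges of a sum are those of the summands. Hence
$$\text{a connected tame element is simple.}\tag{C}$$
We also need the following parity rule:
$$\text{a closed path of moves }\theta_q^{\pm1}\text{ uses each }q\text{ an even number of times.}\tag{P}$$
Otherwise, choose $q=(a,b,t)$ with $b$ maximal among the sites used an odd number of times. The exponent at $(a,b+1,\frac12-t)$ would change parity an odd number of times.

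## 4. The largest exponent

Fix a class and a height $H$. In this section $\tau=F\rtimes\sigma$ with $F$ simple and $h(\tau)\le H$.

**Lemma 4.1.** *Let $T$ be a product of segments $\delta[-H,y]$ of the class, with $y\le H$. Then $T\rtimes\tau$ has a unique irreducible subrepresentation, and it occurs with multiplicity one. Moreover, $\tau\hookrightarrow T\rtimes\tau'$ for some such $T$ and some irreducible $\tau'$ with $h(\tau')<H$.*

*Proof.* We reorder segments as in [BH, §3.2], using the subrepresentation form of the Langlands classification. A Langlands segment of $\tau$ that is linked to $\delta[-H,y]$ begins and ends later, so it has a larger centre. Thus $\delta[-H,y]$ can be moved between the front and its place in the Langlands order. A segment $\delta[-H,H]$ moves into the tempered part, which stays irreducible by (T4). Both assertions follow. ∎

**Lemma 4.2.** *If $p$ is a free site of height $H$, then $X_pF$ is simple. If $h(F)<H$, then $MF$ is simple for every positive monomial $M$ in the sites of height $H$.*

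*Proof.* It suffices to treat a single free site, and a product of distinct roots when $h(F)<H$. We use induction on the largest $b$. Let $X=\prod u_{a_i,b_i}(-t)$ be the corresponding irreducible representation.

By (T1a), $X$ commutes with every cuspidal representation in the support of $\tau$ and with its dual. Also $X\rtimes\sigma$ is irreducible. Embed $\tau$ in a representation induced from cuspidals. The standard operator then factors into operators with invertible leading terms, so $X\rtimes\tau\cong X^\vee\rtimes\tau$.

We have $X\hookrightarrow\Delta\times X^-$. Here $\Delta$ is the product of the first segments of the factors, which all begin at $-H$, and $X^-=\prod u_{a_i,b_i-1}(\frac12-t)$. Write $\tau\hookrightarrow T\rtimes\tau'$ as in Lemma 4.1. Then
$$X\rtimes\tau\hookrightarrow T\times X\rtimes\tau'\hookrightarrow T\times\Delta\rtimes(X^-\rtimes\tau').$$
If $t=0$, then $X^-$ is trivial or a root of height $H$. If $t>0$, its nontrivial factors are free sites of the height preceding $H$. In both cases $X^-\rtimes\tau'$ is irreducible by induction.

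By Lemma 4.1, $X\rtimes\tau$ has an irreducible socle of multiplicity one. It is also self-dual, so it is irreducible. ∎

A *rim site* is a free site of the class whose height immediately precedes $H$.

**Lemma 4.3.** *Let $p=(v,t)$ be a rim site and $X=u_v(\pm t)$. There are an irreducible $W$ and a surjection $W\times X\to Z$, where $Z$ or $Z^\vee$ is the variable of a free site of height $H$, such that*
$$\operatorname{ord}_pW=-1,\qquad \operatorname{res}_pW=(1+\theta_p^{\epsilon})Z\quad\text{for some }\epsilon=\pm1 .$$

*Proof.* Removing the last segment, or the left ends of all segments, from a Speh representation gives
$$u_{a,b+1}(s+\tfrac12)\hookrightarrow u_{a,b}(s)\times u_{a,1}(s+\tfrac{b+1}2),$$
$$u_{a+1,b}(s-\tfrac12)\hookrightarrow u_{a,b}(s)\times u_{1,b}(s-\tfrac{a+1}2).$$
For $t>0$, use the first embedding with $s=-t$ or the second with $s=t$. This gives $Z\hookrightarrow X\times W$, and only one exponent of $W$ lies outside the support of $X$.

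For $t=0$, combine the two embeddings:
$$Z=u_{a+1,b+1}\hookrightarrow X\times\delta\times\zeta,\qquad \delta=u_{a,1}(\tfrac{b+1}2),\quad\zeta=u_{1,b+1}(-\tfrac a2).$$
Choose a constituent $W$ of $\delta\times\zeta$ with $Z\hookrightarrow X\times W$. Here $d(X,\delta)\le1$, and $\zeta$ commutes with $X$ by (T1a).

In every case $d(X,W)\le1$, and $W\times X$ surjects onto $Z$ by Gelfand–Kazhdan duality. Since $Z$ is prime, $X\times W$ is reducible. So $XW=Z+S$ in $R_H$, where $S$ is irreducible and commutes with $X$.

Expand in the cluster $(x_w)$, which contains $X=x_v$ and $Z$. Every $x_w$ commutes with $X$. Extend $o_X$ additively to Laurent monomials. By (T2a), it is constant on the monomials of $S$. By (T2b) applied to $x_v'$, it takes the value $\pm1$ on $\theta_p$. So $S$ contains no pair $m,\theta_pm$. In particular $S$ has no pole at $v$.

Thus $W$ has a simple pole with residue $Z+\bar S$. By $(*)$ this residue is a sum of pairs $m+\theta_pm$. Each pair has a member on which $o_X\ne o_X(S)$, and only the term $Z$ can supply it. So there is exactly one pair, and it contains $Z$.

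The resulting congruence passes to $\mathcal R$, because root variables are not zero divisors modulo $X_p$. ∎

**Corollary 4.4.** *Suppose that $\operatorname{ord}_pF=-1$ at a rim site $p$, and let $X=u_v(\pm t)$.*

- (a) *If $S\rtimes\sigma$ is an irreducible subrepresentation of $X\rtimes\tau$, then $\operatorname{res}_pF\le(1+\theta_p^\epsilon)\bar S$ coefficientwise.*
- (b) *If $S\rtimes\sigma$ is an irreducible subrepresentation of $X\times X^\vee\rtimes\tau$, then $\operatorname{ord}_pS\le1$.*

*Proof.* (a) By Lemma 4.2, $Z\rtimes\tau$ is irreducible. By (T6), it is a quotient of $W\rtimes(S\rtimes\sigma)$. So $WS-ZF$ is effective. As a constituent of $X_pF$, the element $S$ has no pole at $p$. Take residues.

(b) Let $W',Z'$ be the data of Lemma 4.3 for $X^\vee$. Since $Z'$ commutes with every cuspidal representation in the support of $W$, we have surjections
$$W\times W'\times X^\vee\times X\to W\times Z'\times X\cong Z'\times W\times X\to Z'\times Z.$$
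The representations $X^\vee\times X$ and $Z'\times Z\rtimes\tau$ are irreducible. Apply (T6) to a suitable constituent of $W\times W'$. It follows that $WW'S-ZZ'F$ is effective. Hence $-1\ge\operatorname{ord}_pS-2$. ∎

## 5. Connectedness

**Theorem 5.1.** *Every simple tame element $F$ is connected.*

*Proof.* We use induction first on the total number of heights, over all classes, that are at most $h(F)$, and then on the number of sites where $F$ has a pole. The case $F=1$ is trivial. Fix a class occurring in $F$ and put $H=h(F)$.

**Case 1: $F$ has no pole on the rim.** As in the proof of Lemma 3.1, there is a positive monomial $M$ in the sites of height $H$ such that $\operatorname{lt}M$ and $\operatorname{lt}F$ have the same segments of height $H$. The remaining segments of $\operatorname{lt}M$ form $\operatorname{lt}U$, for a positive monomial $U$ in rim sites.

Let $F_1$ be the simple element obtained by deleting the segments of height $H$ from the Langlands data of $F$. By Lemma 4.2, $MF_1$ is simple. Its leading term is $\operatorname{lt}(UF)$, so it is a constituent of $UF$. Its monomials are $M$ times those of $F_1$. Therefore $\operatorname{ord}_pF_1\ge\operatorname{ord}_pU$ at every rim site.

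Clearing the other denominators and using Lemma 3.1, we find that $U$ divides $F_1$ in $\mathcal R$. Let $F_2$ be the simple element with leading term $\operatorname{lt}F_1/\operatorname{lt}U$. Then $MF_2$ is simple and has leading term $\operatorname{lt}F$. So $F=MF_2$.

No site of height $H$ occurs in $F_2$. Hence multiplication by $M$ carries its monomials and edges to those of $F$. By induction $F_2$ is connected, and so is $F$.

**Case 2: $F$ has a pole at a rim site $p$.** Put $X=X_p$ and $\tau=F\rtimes\sigma$. Each simple constituent $S$ of $XF$ is tame and has fewer poles than $F$. So it is connected by induction. It has no $p$-edge, which has two consequences. By (P), it contains no pair $m,\theta_pm$. By (C), $XS$ is simple.

Let $S$ correspond to an irreducible subrepresentation of $X\rtimes\tau$. The elements $\bar S$ and $\theta_p^\epsilon\bar S$ are multiplicity free and have no common monomial. By Corollary 4.4(a), $\operatorname{res}_pF$ is multiplicity free, and $\bar S$ contains at least half of its monomials. In particular $S$ occurs once in $XF$.

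There is a second simple element $S'\ne S$ corresponding to a subrepresentation of $X\rtimes\tau$ or of $X^\vee\rtimes\tau$. Otherwise $S$ would be both the socle and a quotient of $X\rtimes\tau$, which forces $XF=S$. This is impossible because $F$ has a $p$-edge.

By Corollary 4.4(a), $\bar S'$ also contains at least half of the monomials of $\operatorname{res}_pF$. Hence
$$\operatorname{res}_pF=\bar S+\bar S'.$$
So $S'$ occurs once, and all other constituents of $XF$ have $\operatorname{ord}_p\ge1$.

Consider the self-dual representation $V=X\times X^\vee\rtimes\tau$. Its constituents are $X$ times those of $XF$. By Corollary 4.4(b), only $XS$ and $XS'$ can be subrepresentations. They have multiplicity one, so by self-duality every irreducible subrepresentation of $V$ is a direct summand. Thus $V$ equals its socle, and
$$XF=S+S'.$$

Both $S/X$ and $S'/X$ are connected by edges of $F$ at sites other than $p$. By (P), every $p$-edge joins one to the other. By (P) again, they have no monomial in common. So $F$ is connected. ∎

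## 6. Unitarity of monomials and edges

Let $Y$ be of good parity and of Arthur type. Call $v$ *regular* if $u_v\rtimes Y$ is irreducible. Put $\eta_v=1$ if $u_v(\frac12)\rtimes Y$ is reducible, and $\eta_v=0$ otherwise. By (T3) and (T4), bad vertices are regular and good vertices have $\eta_v=0$. Call a monomial *even* if it satisfies condition (2) of Theorem A.

**Lemma 6.1.** *For a positive monomial $m$, the representation $m\rtimes Y$ is unitary if and only if $m$ is even.*

*Proof.* Move the twists $0$ and $\frac12$ slightly into $(0,\frac12)$. The family stays irreducible. Now apply (T5). ∎

**Lemma 6.2.** *If $\eta_v=1$ and all neighbours of $v$ are regular, then $u_v(s)\rtimes Y$ is not unitary for $\frac12<s<1$.*

*Proof.* Put $u=u_v$, and let $C_1,C_2$ be the two products in (T1b). By (T4), each $C_i\rtimes Y$ is irreducible. They are distinct, because their standard modules have different degrees.

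We have $u(\frac12)^2\rtimes Y=C_1\rtimes Y+C_2\rtimes Y$. So $u(\frac12)\rtimes Y$ has exactly two constituents $Y_1,Y_2$, with
$$u(\tfrac12)\rtimes Y_i=C_i\rtimes Y.$$

Induction with $u(\frac12)$ is injective on the Grothendieck group. Indeed, its part of top degree is induction with a product of segments. A non-unitary segment acts injectively on the basis of standard modules, and a unitary segment sends distinct tempered representations to sums with no common constituent. It follows that $C_2\rtimes Y_1=C_1\rtimes Y_2$ in the Grothendieck group.

The standard operator on $u(s)\rtimes Y_i$ has an invertible leading term at $s=\frac12$. Let $k_i$ be its order. On $u(s)\rtimes(C_j\rtimes Y_i)$, the standard operator is this one composed with two general linear operators. Those two are transposes of each other, and their leading terms are invertible. So the composite has an invertible leading term of order congruent to $k_i$ modulo $2$. Passing to a common constituent of $C_2\rtimes Y_1$ and $C_1\rtimes Y_2$ gives $k_1\equiv k_2\pmod 2$.

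The Jantzen sum $\sum_k k\cdot[\text{layer }k]$ of an operator is additive under composition and in exact sequences. For the operator on $u(s)\rtimes(u(\frac12)\rtimes Y)$, it is $\sum_i k_i\,C_i\rtimes Y$. Factor this operator into three steps:

- exchanging $u(s)$ and $u(\frac12)$, which contributes equal coefficients;
- the operator on $u(s)\rtimes Y$, which contributes the Jantzen levels $j_i$ of the $Y_i$;
- exchanging $u(\frac12)$ and $u(-s)$, which contributes coefficients differing by one, by (T2b).

Hence $j_1-j_2$ is odd. Since $v$ is bad, $u(s)\rtimes Y$ is unitary for $0<s<\frac12$. Its form is therefore indefinite for $\frac12<s<1$. ∎

For a free site $p=(v,t)$ and a positive monomial $m$ not involving $p$, put
$$E_p(m)=(\overline{A_pm}+\overline{B_pm})/X_p,\qquad k(m)=\sum_{t'>t}n_{(v,t')}(m).$$
Every $p$-edge takes this form after multiplication by a large monomial in the other free variables.

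If $t>0$, then $E_p(m)=u_v(1-t)\,m$. If $t=0$, then $E_p(m)$ is the only edge of the tame element $u_v(1)\,m$, so it is a simple constituent by Theorem 5.1. If both monomials of $E_p(m)$ are even, then all neighbours of $v$ are regular, because $\theta_p$ changes the parity at each of them.

**Proposition 6.3.** *Suppose that both monomials of $E_p(m)$ are even. Then $E_p(m)\rtimes Y$ is unitary if and only if $k(m)\equiv\eta_v\pmod2$.*

*Proof for $t>0$.* Put $s=1-t$. The representation $u_v(s)\times m'\rtimes Y$ is irreducible for every positive monomial $m'$ not involving $p$. So the following operations preserve both unitarity and non-unitarity:

- moving the twists in $m'$, provided those at $v$ do not cross $t$;
- inserting or deleting a pair $u_w(t')\times u_w(-t')$ with $0<t'<\frac12$ and $(w,t')\ne p$;
- inserting or deleting a single factor $u_w(\varepsilon)$, with $w$ regular and $\varepsilon$ small, by moving $\varepsilon$ to $0$.

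By evenness, these operations reduce us to
$$\Pi(t')=u_v(s)\times u_v(t')\rtimes Y,\qquad 0<t'<\tfrac12,$$
where $t'<t$ if $k(m)$ is even and $t'>t$ if it is odd.

The constituents of $\Pi(t)$ are $A_p\rtimes Y$ and $B_p\rtimes Y$. Both are unitary by Lemma 6.1. The only factor of the long intertwining operator that degenerates at $t'=t$ is the one exchanging $u_v(s)$ and $u_v(-t')$. By (T2b), the form changes sign on exactly one of the two constituents. So $\Pi(t')$ is unitary on exactly one side of $t$.

It remains to decide the side $t'<t$. If $\eta_v=0$, we may move $s$ below $\frac12$ without reducibility. We reach an even positive monomial, so this side is unitary. If $\eta_v=1$, then $v$ is regular and we may delete $u_v(t')$. By Lemma 6.2, this side is not unitary. ∎

Now let $p=(v,0)$ and $X=u_v$. For $\Pi$ of finite length, let $r_\Pi$ be the leading coefficient at $z=0$ of the standard operator
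$$J_\Pi(z):X(z)\rtimes\Pi\to X(-z)\rtimes\Pi .$$
Suppose that $\Pi$ is irreducible and unitary. Then $J_\Pi(z)^*J_\Pi(z)$ is scalar for imaginary $z$, and so is $J_\Pi(-z)J_\Pi(z)$. Hence $r_\Pi$ is invertible and $r_\Pi^2$ is scalar.

**Lemma 6.4.** *Let $\Pi$ have class $F\rtimes Y$.*

- (a) *If $r_\Pi$ is scalar, then $F$ has no pole at $p$.*
- (b) *If $\Pi$ is irreducible and unitary, then $\operatorname{ord}_pF\ge-1$.*

*Proof.* (a) Let $M$ be an irreducible representation commuting with $X$. The operator $J_{M\rtimes\Pi}(z)$ moves $X(z)$ past $M$, applies $J_\Pi(z)$, and moves $X(-z)$ back. If $J_\Pi$ has a scalar leading term, so does $J_{M\rtimes\Pi}$. Their ratio is $(-1)^{o_X(M)}$ times a term depending only on the cuspidal support of $M$; the sign comes from replacing $z$ by $-z$ in the last step. A scalar leading term is inherited by all subquotients.

For a positive monomial $m$, the leading term of $J_{m\rtimes Y}$ is scalar by Schur's lemma. The representations $A_p$ and $B_p$ are the two constituents of $X\times X(1)$. They have the same cuspidal support, and their values of $o_X$ differ by one. So the leading terms for $A_pm\rtimes Y$ and $B_pm\rtimes Y$ are opposite.

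Suppose that $F$ has a pole at $p$. By Proposition 3.2(d), it contains a pair $m_1,\theta_pm_1$. For a large positive monomial $U$ in free variables, $Um_1$ and $U\theta_pm_1$ are constituents of $A_pm$ and $B_pm$ for a single positive $m$. Their leading terms are therefore opposite. But both occur in $U\rtimes\Pi$, whose leading term is scalar. This is a contradiction.

(b) The representation $X\rtimes\Pi$ is the direct sum of the eigenspaces of $r_\Pi$. Since $X\times X$ is irreducible, $r_{X\rtimes\Pi}$ is a scalar multiple of the operator induced from $r_\Pi$. So (a) applies to each eigenspace, and $XF$ has no pole at $p$. ∎

*Proof of Proposition 6.3 for $t=0$.* The vertex $v$ and its neighbours are regular, and $m$ is even. Put $\Pi=E_p(m)\rtimes Y$.

Suppose that $k(m)\equiv\eta_v$. By the case $t>0$, the representation $u_v(s)\times m\rtimes Y$ is unitary for $s$ just below $1$. Its limit contains $\Pi$, so $\Pi$ is unitary.

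Suppose that $k(m)\not\equiv\eta_v$. The same argument applied to $u_v(\varepsilon)m$ shows that $u_v(\varepsilon)\rtimes\Pi$ is unitary for small $\varepsilon>0$. If $\Pi$ were unitary as well, a scalar multiple of $J_\Pi(\varepsilon)$ would be positive definite. Then a nonzero multiple of $r_\Pi$ would be positive semidefinite. Since $r_\Pi^2$ is a nonzero scalar, $r_\Pi$ would be scalar. This contradicts Lemma 6.4(a). ∎

## 7. Proof of Theorem A

Let $U$ be a product of high powers of $X_q\times X_q^\vee$, where $q$ runs over a large finite set of free sites. It is an irreducible unitary representation. For each of these sites $p$, write $U=U_p\times U^p$, where $U_p$ consists of the factors at $p$. Multiplication by these elements does not change the parities in (2) and (3).

**Necessity.** Let $\pi$ be unitary. By (T5), $Y$ is of Arthur type. All constituents of $U\rtimes\pi$ and of $U^p\rtimes\pi$ are unitary.

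At a site with $t=0$, condition (1) is Lemma 6.4(b). Suppose that $F_\pi$ has a pole of order $k\ge2$ at a site with $t>0$. By Proposition 3.2(c), $U^p\rtimes\pi$ has an irreducible constituent $u_v(1-t)^km\rtimes Y$. This is induced from $u_v(1-t)\times u_v(t-1)$ and a Hermitian representation. So it is not unitary, by (T1d). This proves (1).

The constituents of $U\rtimes\pi$ are the representations $Um\rtimes Y$, where $m$ runs over the monomials of $F_\pi$. Lemma 6.1 gives (2).

The tame element $U^pF_\pi$ has no poles except at $p$. By Theorem 5.1, each of its $p$-edges is a simple constituent. Proposition 6.3 gives (3).

**Sufficiency.** Assume the conditions of the theorem. By Theorem 5.1, $F_\pi$ is connected. Fix a nondegenerate invariant Hermitian form on $\pi$, and give $U\rtimes\pi$ and $U^p\rtimes\pi$ the induced forms.

These representations are multiplicity free, and their constituents are Hermitian. An irreducible subrepresentation cannot be isotropic, since it would then occur twice. Hence each is the orthogonal direct sum of its constituents.

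By (2) and Lemma 6.1, each summand $Um\rtimes Y$ of $U\rtimes\pi$ is unitary. So the form has a definite sign $\epsilon(m)$ on it.

Let $\{m,m'\}$ be a $p$-edge of $F_\pi$. By (3) and Proposition 6.3, the summand $U^p(m+m')\rtimes Y$ of $U^p\rtimes\pi$ is irreducible and unitary. The form is definite on it, and remains definite after induction with $U_p$. Therefore $\epsilon(m)=\epsilon(m')$.

Since $F_\pi$ is connected, $\epsilon$ is constant. The form on $U\rtimes\pi$ is definite, and hence so is the form on $\pi$. ∎

## 8. Proof of Corollary B

Let $V$ be the space defining the group of $\xi$. If $\xi$ is unitary, then $\theta_N(\xi)$ is unitary by Li's stable range theorem [Li1].

Conversely, suppose that $\theta_N(\xi)$ is unitary. As a quotient of the Weil representation, it has rank at most $\dim V$ in Howe's sense. By the classification of unitary representations of low rank [Li2],
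$$\theta_N(\xi)\cong\theta_N(\xi')\otimes\chi .$$
Here $\xi'$ is a unitary representation of the group of a space $V'$ with $\dim V'\le\dim V$. The character $\chi$ is trivial unless the target group is orthogonal.

By [Ku], the cuspidal support of a lift to a large group consists of a string of characters and of other factors whose exponents are bounded independently of $N$. For unitary $\xi'$ this bound depends only on $\dim V$. Compare the largest exponent on the two sides, and the character that carries it. For large $N$ this shows that $V$ and $V'$ have the same dimension and discriminant, and that $\chi\in\{1,\det\}$.

The conservation relation [SZ] excludes both $V'\not\cong V$ and $\chi=\det$. By Howe duality $\xi\cong\xi'$, so $\xi$ is unitary. ∎
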